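\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\GP}{\mathit{GP}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\br}[2]{\langle\, #1\mid #2\,\rangle}

\begin{document}
\title{A Littlewood--Richardson rule for factorial Schur\\
$P$-functions and their $K$-theoretic analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

The factorial Schur functions $s_\la(x|a)$ are deformations of the Schur
polynomials in $x=(x_1,\dots,x_N)$ that depend on a sequence of parameters
$a$. Molev and Sagan~\cite{MS} found a combinatorial rule for the
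coefficients in
\begin{equation}\label{ms}
s_\theta(x|b)\,s_\mu(x|a)=\sum_\nu m_{\theta\mu}^\nu(a,b)\,s_\nu(x|a),
\end{equation}
where $\theta$ is a skew shape and $b$ is a second sequence. For a
partition $\theta$ and $b=a$, these are the structure constants of the
torus-equivariant cohomology of a Grassmannian. Rules that display their
positivity in the sense of Graham~\cite{G} were given by Knutson and
Tao~\cite{KT}, Molev~\cite{M} and Kreiman~\cite{K}, and equivariant
$K$-theory was treated by Pechenik and Yong~\cite{PY}. The problem with two
sequences has been solved for permutations with separated
descents~\cite{FGX,S1}, and there are now counting rules for arbitrary
products of ordinary Schubert polynomials~\cite{L,HY}. All of this work
concerns Lie type~$A$.

The maximal isotropic Grassmannians lead to a larger family of
coefficients. Let $\be$ be an indeterminate, let $a=(a_0,a_1,\dots)$, and
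put
$$
x\oplus y=x+y+\be xy,\qquad x\ominus y=\frac{x-y}{1+\be y},\qquad
[y|a]^k=(y\ominus a_0)\cdots(y\ominus a_{k-1}).
$$
For a strict partition $\la$ of length $r=l(\la)\le N$, Ikeda and
Naruse~\cite{IN} define
\begin{equation}\label{GP}
\GP_\la(x|a)=\frac1{(N-r)!}\sum_{w\in S_N}w\Biggl(\,\prod_{i=1}^r
[x_i|a]^{\la_i}\prod_{j=i+1}^N\frac{x_i\oplus x_j}{x_i\ominus x_j}\Biggr).
\end{equation}
(Their parameters are our $\ominus a_c=0\ominus a_c$.) We put $\GP_\la=0$
if $l(\la)>N$. At $\be=0$ one gets Ivanov's factorial Schur $P$-functions
$P_\la(x|a)$~\cite{Iv}. We shall determine the coefficients in
\begin{equation}\label{cab}
\GP_\la(x|b)\,\GP_\mu(x|a)=\sum_\nu c_{\la\mu}^\nu(a,b)\,\GP_\nu(x|a).
\end{equation}
For $b=a$ they describe the equivariant $K$-theory of the maximal
orthogonal Grassmannians~\cite{IN}. At $\be=0$ they also describe the
equivariant cohomology of the Lagrangian Grassmannian~\cite{I1}.

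When $a=b=0$, positive rules are due to Worley~\cite{W} and
Stembridge~\cite{St} for $\be=0$, and to Clifford, Thomas and
Yong~\cite{CTY} for general $\be$. The equivariant problem is the subject
of a lecture by Ikeda~\cite{I2}, and it is recorded as unsolved, already for
$\be=0$ and $b=a$, in~\cite{RYY} and~\cite[Problem~1.2]{R}. For $\be=0$ and
a one-row shape $\la$ there are Pieri rules of Li and Ravikumar~\cite{LR}
and of Cho and Ikeda~\cite{CI}. Samuel~\cite{S2} recently obtained such
rules with two sequences and conjectured positivity for all shapes.

Theorem~\ref{main} gives a subtraction-free rule for $c_{\la\mu}^\nu(a,b)$,
valid for all three shapes, all $\be$, and independent $a$ and $b$. The
rule is a weighted count of the ways to play a game with particles joined
by arcs. In Section~\ref{appl} we show that for $b=a$ each of its terms is
positive in the sense of Graham and of Anderson, Griffeth and
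Miller~\cite{AGM}. This solves the problem just mentioned, together with
its $K$-theoretic version for the orthogonal Grassmannians. We also show
that all the coefficients in~(\ref{ms}), skew shapes included, are computed
by the opening phase of the same game. For the $K$-theory of the Lagrangian
Grassmannian we obtain only a formula with signs.

The use of transition equations to find Littlewood--Richardson coefficients
goes back to Lascoux and Sch\"utzenberger~\cite{LS}. The equation we need
is due to Marberg and Pawlowski~\cite{MP}, and for $\be=0$ to Hamaker,
Marberg and Pawlowski~\cite{HMP}. We apply it inside a contour integral of
a kind familiar from Pfaffian formulas for degeneracy loci; see~\cite{HIMN}.
The new work lies in controlling this integral when two particles collide.

\section{Preliminaries}\label{prelim}

We work over the field $\F=\mathbb Q(\be,a,b)$. The map $y\mapsto1+\be y$
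turns $\oplus$ and $\ominus$ into multiplication and division. Write
$A_c=1+\be a_c$, and $U_i=1+\be u_i$ for variables $u_1,u_2,\dots$. Let
$s_i=(i\ i{+}1)$ and
$$
\pi_if=\frac{U_{i+1}f-U_i\,s_if}{u_i-u_{i+1}}
=\frac{f}{u_i\ominus u_{i+1}}+\frac{s_if}{u_{i+1}\ominus u_i}.
$$
Then $\pi_if=-\be f$ if and only if $s_if=f$. If $f(u_1;u_2,\dots,u_n)$ is
symmetric in its last $n-1$ variables, Lagrange's formula for divided
differences, applied to $U_2\cdots U_nf$, gives
\begin{equation}\label{sym}
\pi_{n-1}\cdots\pi_1f=\sum_{i=1}^n
\frac{f(u_i;u_1,\dots,\widehat{u_i},\dots,u_n)}{\prod_{m\ne i}(u_i\ominus u_m)}.
\end{equation}

A \emph{matching} is a fixed-point-free involution $z$ of $\{1,2,\dots\}$
that agrees with $\Theta=(12)(34)\cdots$ at all large integers. Its cycles
are its \emph{arcs}, and $z(i)$ is the \emph{partner} of $i$. We call $i$
an \emph{ascent} if $z(i)<z(i+1)$, and a \emph{descent} if $z(i)>z(i+1)$
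and $z(i)\ne i+1$. A \emph{cell} of $z$ is a pair $(r,t)$ with
$$
r<t,\qquad z(r)>t,\qquad z(t)>r.
$$
Order the cells first by $t$ and then by $r$. Every $z\ne\Theta$ has a
cell, and we call the last one its \emph{corner}.

Given an arc $j<k$ of a matching $v$, call $i<j$ a \emph{pivot} if
\begin{itemize}
\item $v(i)<i$ or $j<v(i)<k$, and
\item there is no $e$ with $i<e<j$ and $v(i)<v(e)<k$.
\end{itemize}
The function $v$ decreases on the pivots, and the partner of a pivot is not
a pivot. If some $m<j$ has $v(m)<k$, then the largest such $m$ is a pivot.
So there are no pivots exactly when $v(m)>k$ for all $m<j$. For a set
$I=\{i_1<\dots<i_t\}$ of pivots, let $v_I$ be obtained by conjugating $v$
successively by $(i_1\,j),\dots,(i_t\,j)$. Thus $v_I$ joins
$$
i_1,\ i_2,\ \dots,\ i_t,\ j\qquad\text{to}\qquad
k,\ v(i_1),\ \dots,\ v(i_{t-1}),\ v(i_t),
$$
respectively, and has the other arcs of $v$. Similarly, $l>k$ is a
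\emph{right pivot} if $v(l)>l$ or $j<v(l)<k$, and there is no $e$ with
$k<e<l$ and $j<v(e)<v(l)$. For a set $L$ of right pivots, $v^L$ is obtained
by conjugating by the $(k\,l)$, $l\in L$, in decreasing order of $l$.
Finally, for even $M$ let $w_M$ be the matching that reverses $1,\dots,M$
and agrees with $\Theta$ afterwards.

We need the following facts about the polynomials of Wyser and
Yong~\cite{WY}. They are taken from~\cite[\S2.4, Proposition~3.6 and
Theorem~3.8]{MP}.

\begin{thm}[Marberg--Pawlowski]\label{MP}
There are polynomials $\G_z\in\mathbb Z[\be][u_1,u_2,\dots]$, indexed by
matchings, with the following properties.
\begin{enumerate}
\item[(a)] $\G_{w_M}=\prod_{r<t\le M-r}(u_r\oplus u_t)$. If $i$ is a
descent of $z$ then $\pi_i\G_z=\G_{s_izs_i}$. Otherwise
$\pi_i\G_z=-\be\G_z$.
\item[(b)] If the cells of $z$ are the $(r,t)$ with $r<t\le r+\rho_r$ for a
strict partition $\rho$, then $\G_z$ is the product of $u_r\oplus u_t$ over
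the cells. In particular $\G_\Theta=1$.
\item[(c)] For an arc $j<k$ of $v$ put $T(v,j)=\sum_I\be^{|I|}\G_{v_I}$,
summed over all sets of pivots. Then
$U_jU_k\,T(v,j)=\sum_L\be^{|L|}\G_{v^L}$, summed over all sets of right
pivots.
\end{enumerate}
\end{thm}

An ascent $i$ of $z$ is a descent of $s_izs_i$. Hence every $\G_z$ is
obtained from some $\G_{w_M}$ by applying operators $\pi_i$ at descents.

\begin{lem}\label{corner}
Let $z$ have corner $(j,k)$. Put $l=z(j)$ and $v=(k\,l)z(k\,l)$, so that
$v(j)=k$.
\begin{enumerate}
\item[(a)] If $k<m<l$ then $z(m)<j$.
\item[(b)] Every cell of $v$ is a cell of $z$, and every cell of every
$v_I$ precedes $(j,k)$.
\item[(c)] $\be\G_z=U_jU_k\,T(v,j)-\G_v$.
\end{enumerate}
\end{lem}

\begin{proof}
If (a) failed, $(j,m)$ would be a cell after the corner.

Let $(r,t)$ be a cell of $v$. The matchings $z$ and $v$ agree on
$1,\dots,j-1$, and $z(j)>v(j)$. So $(r,t)$ is a cell of $z$ if $r\le j$. If
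$r>j$, the arcs of $v$ through $r$ and $t$ lie to the right of $j$, so by
(a) they have no endpoint among $k,\dots,l-1$. Replacing $l$ by $k$ gives
two arcs of $z$ in the same relative position, and hence a cell of $z$.
That cell would follow the corner if $l\in\{r,t\}$, so it is $(r,t)$.
Next, $v_I$ differs from $v$ only in arcs inside $[1,k]$, so it has no cell
with $t>k$. Since $v_I(k)\le j$, its cells $(r,k)$ have $r<j$. This
proves~(b).

For (c) it is enough to see that $l$ is the only right pivot. By (a) it is
the smallest one. A right pivot $l'>l$ would satisfy $v(l')<v(l)$. Then
$(v(l'),l)$ or $(l,l')$ would be a cell of $v$, according as $v(l')<k$ or
$v(l')>l'$. Both contradict~(b).
\end{proof}

Now take $n$ variables $x$. With $\la'=(\la_2,\la_3,\dots)$,
definition~(\ref{GP}) gives
\begin{equation}\label{rec}
\GP_\la(x|a)=\sum_{i=1}^n[x_i|a]^{\la_1}\,
\GP_{\la'}(x_1,\dots,\widehat{x_i},\dots,x_n|a)
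\prod_{m\ne i}\frac{x_i\oplus x_m}{x_i\ominus x_m}.
\end{equation}
Let $\bar\la$ be the set of parts of $\la$, with $0$ adjoined if
$l(\la)\not\equiv n\pmod2$. For $l(\la)\le n$ let $z_\la$ be the matching
that joins the last $|\bar\la|$ of the points $1,\dots,n$, in increasing
order, to the points $n+1+c$, $c\in\bar\la$, and joins the remaining points
in consecutive pairs. Whenever a polynomial in $u$ is used as a function of
$x$, we substitute
\begin{equation}\label{sub}
u=(x_1,\dots,x_n,\ominus b_0,\ominus b_1,\dots).
\end{equation}
The next lemma is a factorial form of the stable limit found in~\cite{MP}.

\begin{lem}\label{grass}
$\GP_\la(x|b)=\G_{z_\la}$.
\end{lem}

\begin{proof}
Let $r=l(\la)$. Join $i$ to $n+1+\la_i$ for $i\le r$, and join the other
points in consecutive pairs. This matching has the cells $(i,t)$ with
$i\le r$ and $i<t\le n+\la_i$. By Theorem~\ref{MP}(b) its polynomial is
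$\prod_{i\le r}[x_i|b]^{\la_i}\prod_{i<m\le n}(x_i\oplus x_m)$. Apply
$\pi_{n-1}\cdots\pi_i$ for $i=r,r-1,\dots,1$ in turn. Each operator acts at
a descent, and the result is $\G_{z_\la}$. By~(\ref{sym}) and~(\ref{rec})
it is also $\GP_\la(x|b)$.
\end{proof}

Let $\Gamma_n$ be the ring of symmetric polynomials
$h\in\F[x_1,\dots,x_n]$ for which
$h^\circ=h(x_1,\dots,x_{n-2},y,\ominus y)$ does not depend on $y$. (There
is no condition if $n<2$.) By~(\ref{rec}) and induction, $\GP_\la(x|a)$
lies in $\Gamma_n$, the map $h\mapsto h^\circ$ sends it to $\GP_\la$ in
$n-2$ variables, and it has degree at most $\la_1$ in each variable.

To extract coefficients we define, for integers $q_1,\dots,q_n\ge-1$,
$$
J_q(f)=\frac1{(2\pi\sqrt{-1})^n}\oint\!\cdots\!\oint f(x)
\prod_{i<m}\frac{x_m\ominus x_i}{x_m\oplus x_i}\,
\prod_{i=1}^n\frac{dx_i}{[x_i|a]^{q_i+1}} .
$$
The contours are $|x_i|=4^i$, and $f$ is holomorphic for $|x_i|\le4^n$. The
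parameters are taken to be generic complex numbers with $|a_c|<1$ and
$|\be|<4^{-n-1}$. This loses nothing, since all our identities are between
rational functions of the parameters. On the contours
$\frac45|x_i|\le|{\ominus}x_i|\le\frac43|x_i|$, so the pole
$x_m=\ominus x_i$ lies inside the $m$th contour exactly when $i<m$. If
$e_r$ is the $r$th unit vector and $q_r\ge0$, then
\begin{equation}\label{step}
J_q\bigl((1+\be x_r)f\bigr)=A_{q_r}\bigl(J_q(f)+\be J_{q-e_r}(f)\bigr).
\end{equation}
Also $J_q=0$ if $q_1=-1$, since the first contour then encloses no pole.

\begin{lem}\label{supp}
Let $0\le q_1<\dots<q_n$. Then $J_q$ is an $\F$-linear combination of
evaluations at points $(t_1,\dots,t_n)$ of the following kind. Each $t_i$
is $a_c$ or $\ominus a_c$ for some $c\le q_i$, and for each $c$ the
coordinates in $\{a_c,\ominus a_c\}$ read $a_c,\ominus a_c,a_c,\dots$ from
left to right.
\end{lem}

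\begin{proof}
Integrate over $x_1,x_2,\dots$ in turn. Once $t_1,\dots,t_{i-1}$ have been
substituted, the poles inside the $i$th contour come from
$$
\frac1{[x_i|a]^{q_i+1}}\prod_{m<i}\frac{x_i\ominus t_m}{x_i\oplus t_m}
=\prod_{c\le q_i}\frac1{x_i\ominus a_c^*}.
$$
Here $a_c^*$ is $a_c$ or $\ominus a_c$ according as the index $c$ has been
used an even or an odd number of times. These poles are simple.
\end{proof}

\begin{prop}\label{dual}
Let $0\le q_1<\dots<q_n$. Then $J_q(\GP_\mu(x|a))=A_{q_1}\cdots A_{q_n}$ if
the positive entries of $q$ are the parts of $\mu$, and it is $0$
otherwise. The $\GP_\mu(x|a)$ with $l(\mu)\le n$ form a basis of
$\Gamma_n$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. If $q_n>\mu_1$, the
integrand is $O(x_n^{-2})$ at infinity and has no pole in $x_n$ outside the
last contour, so the integral vanishes. If $\mu=\emptyset$, the only other
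case is $q=(0)$, which is clear.

So let $\mu\ne\emptyset$ and $q_n\le\mu_1$. Integrate over $x_n$ the product
of $\GP_\mu$ with the factors involving $x_n$, and call the result
$R(x_1,\dots,x_{n-1})$. By induction it suffices to show that
$R=\delta_{q_n,\mu_1}A_{q_n}\GP_{\mu'}$ at the points of Lemma~\ref{supp}
for $(q_1,\dots,q_{n-1})$. Neither side changes when a pair of coordinates
$a_c,\ominus a_c$ is replaced by a generic pair $y,\ominus y$. After these
replacements, the unpaired coordinates are distinct $a_c$ with $c<\mu_1$.
Now every term of~(\ref{rec}) for $\GP_\mu$ with $i<n$ vanishes. Therefore
$R$ is $\GP_{\mu'}$ times the sum of the residues of
$[x_n|a]^{\mu_1}/[x_n|a]^{q_n+1}$, as required.

It follows that the $\GP_\mu$ are linearly independent. They span $\Gamma_n$
by a dimension count; compare~\cite{IN}. Consider the elements of degree at
most $d$ in each variable. Those with $h^\circ=0$ are divisible by
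$\prod_{i<m}(x_i\oplus x_m)$, so they form a space of dimension
$\binom{d+1}n$. By induction the whole space has dimension at most
$\binom{d+1}n+\binom{d+1}{n-2}+\cdots$. This is the number of $\mu$ with
$\mu_1\le d$ and $l(\mu)\le n$.
\end{proof}

\section{Computing the coefficients}\label{comp}

Picture a row of \emph{sites} $0,1,2,\dots$, followed on the right by a row
of \emph{posts} $0,1,2,\dots$. Finitely many sites $q_1<\dots<q_n$ hold a
\emph{particle}. Number the particles $1,\dots,n$ from the left, and give
post $c$ the number $n+1+c$. A \emph{state} is a pair $(q,z)$, where $z$ is
a matching of the particles and posts in which no two arcs between posts
cross or nest. Equivalently, every cell $(r,t)$ of $z$ has $r\le n$.

The \emph{label} of a particle on site $p$ is $a_p$, and the label of post
$c$ is $\ominus b_c$. A \emph{block} is a maximal run of particles on
consecutive sites. A particle \emph{jumps} by moving to the site just left
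of its block, carrying the end of its arc with it. The points are then
renumbered.

A state with $z=\Theta$ is \emph{final}. Otherwise let $(j,k)$ be the corner
of $z$, and let $v$ be obtained from $z$ by interchanging $k$ and $z(j)$, as
in Lemma~\ref{corner}. Then $j$ is a particle and $j<k$ is an arc of $v$.
Call $r\in\{j,k\}$ \emph{mobile} if it is a particle, its block does not
contain site $0$, and
$$
m\ne v(r)\quad\text{and}\quad v(m)>v(r)\qquad
\text{for every $m<r$ in its block.}
$$
There are two kinds of \emph{moves} from $(q,z)$.
\begin{enumerate}
\item[(M1)] Choose a set $I$ of pivots and a set $E\subseteq\{j,k\}$ of
mobile particles. Replace $z$ by $v_I$ and let the particles in $E$ jump.
Let $\gamma$ be the $\oplus$-sum of the labels that the two points $j,k$
have after the jumps. The \emph{weight} of the move is
$$
\gamma\quad\text{if }I=E=\emptyset,\qquad\qquad
\be^{|I|+|E|-1}(1+\be\gamma)\quad\text{otherwise.}
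$$
\item[(M2)] Suppose that $k$ is a particle, its block contains site $0$, and
there are no pivots. Replace $z$ by $v$ and delete the particles $j,k$
together with their arc. The weight is $1$.
\end{enumerate}

By Lemma~\ref{corner}(b), $(q,v)$ is a state. The rest of a move does not
touch the arcs between posts, so moves lead to states. A move deletes
particles, or lowers $\sum q_i$, or keeps $q$ and leaves only cells that
precede $(j,k)$. Hence only finitely many sequences of moves start at a
given state. We call them \emph{paths}. The weight $\wt(\Pi)$ of a path is
the product of the weights of its moves.

Form the sets $\bar\la,\bar\mu,\bar\nu$ using the parity of $N$. If
$|\bar\la|\le|\bar\nu|$, let $S(\la,\nu)$ be the state with particles on the
sites in $\bar\nu$ and with matching $z_\la$. Thus its rightmost particles
are joined in order to the posts in $\bar\la$. The states $S(\emptyset,\mu)$
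are final, and every final state reachable from $S(\la,\nu)$ has this form.

\begin{thm}\label{main}
If $|\bar\la|>|\bar\nu|$ then $c_{\la\mu}^\nu(a,b)=0$. Otherwise
$$
c_{\la\mu}^\nu(a,b)=\sum_\Pi\wt(\Pi),
$$
summed over all paths $\Pi$ from $S(\la,\nu)$ to $S(\emptyset,\mu)$.
\end{thm}

Some special cases deserve mention.
\begin{enumerate}
\item For $\be=0$ we get a rule for factorial $P$-functions. Only moves with
$|I|+|E|\le1$ and deletions count. A move with $I=E=\emptyset$ has weight
$a_p+a_{p'}$ or $a_p-b_c$, and all the others have weight $1$.
\item For $a=b=0$ the coefficient is $\be^{|\nu|-|\la|-|\mu|}$ times the
number of paths that have no move with $I=E=\emptyset$.
\item For $\mu=\emptyset$ we get the change of basis from $\GP_\la(x|b)$ to
$\GP_\nu(x|a)$.
\end{enumerate}

For example, let $N$ be even, $\la=(2,1)$, $\mu=(3,1)$ and $\nu=(3,2,1)$.
The particles fill the sites $0,1,2,3$, so none is mobile, and
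$z_\la=(12)(36)(47)(58)$. Omitting trailing arcs of $\Theta$, the two paths
begin
\begin{gather*}
z_\la\xrightarrow{I=\{2\}}(14)(25)(36)\xrightarrow{I=\emptyset}(14)(23),\\
z_\la\xrightarrow{I=\emptyset}(12)(36)(45)\xrightarrow{I=\{2\}}(13)(25)(46)
\xrightarrow{I=\{1\}}(14)(23),
\end{gather*}
and both end by deleting the particles on sites $0$ and $2$. So
$$
c_{21,31}^{321}=\bigl(1+\be(a_3\ominus b_0)\bigr)(a_1\oplus a_2)
+(a_3\ominus b_0)\bigl(1+\be(a_2\ominus b_0)\bigr)
\bigl(1+\be(a_1\oplus a_3)\bigr).
$$

The proof occupies the next five propositions. Lemma~\ref{corner}(c)
and~(\ref{step}) move a particle one site to the left, and the difficulty is
that this site may be occupied. The outcome of such a collision depends on
the behaviour of $\G_z$ where $u_i\oplus u_{i+1}=0$, so we study that first.

Let $V$ be the space of polynomials $f(u)$ with the following property: for
all $m<m'$, the substitution $U_m=\tau$, $U_{m'}=\tau^{-1}$ turns $f$ into a
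Laurent polynomial in $\tau$ with exponents between $1-m$ and $m'-2$. For
$f\in V$, let $L_if$ be the coefficient of $\tau^{1-i}$ after the
substitution for the pair $(i,i+1)$, with the remaining variables renumbered
consecutively.

\begin{prop}\label{V}
Every $\G_z$ lies in $V$. Hence $T(v,j)$ and $U_jU_kT(v,j)$ lie in $V$.
\end{prop}

\begin{proof}
If $m+m'\le M$, the substitution kills $\G_{w_M}$. Otherwise at most $m'-2$
of its factors involve $u_m$ and at most $m-1$ involve $u_{m'}$. So
$\G_{w_M}\in V$, and it remains to show that $V$ is preserved by
$$
\pi_rf=\be\,\frac{U_{r+1}f-U_r\,s_rf}{U_r-U_{r+1}}.
$$
Fix $m<m'$. There is nothing to check if $\{r,r+1\}$ and $\{m,m'\}$ are
disjoint. If they are equal, $\pi_r$ sends $\tau^e$ to
$\be(\tau^{e-1}-\tau^{1-e})/(\tau-\tau^{-1})$, whose exponents have absolute
value less than $|e-1|\le m$. In the remaining cases the coefficients of $f$
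and $s_rf$ stay bounded as $\tau\to0$ and as $\tau\to\infty$, and $s_rf$
obeys the bounds for the pair $(s_r(m),s_r(m'))$. These bounds are too weak
only for $r=m$, $\tau\to0$ and for $r=m'$, $\tau\to\infty$, each time by one
power of $\tau$. In both cases the factor $U_r$ supplies that power. The last
assertion follows from Theorem~\ref{MP}(c).
\end{proof}

\begin{prop}\label{piT}
Let $j<k$ be an arc of $v$, and let $T=T(v,j)$.
\begin{enumerate}
\item[(a)] Let $r\in\{j,k\}$ with $r\ge2$ and $r-1\ne j$, and put
$s=s_{r-1}$. Then $L_{r-1}T=0$ and
$$
\pi_{r-1}T=\begin{cases}T(svs,s(j))&\text{if }v(r-1)>v(r),\\
0&\text{if }v(r-1)<v(r).\end{cases}
$$
In the first case $svs$ has the same pivots as $v$, and $(svs)_I=sv_Is$.
\item[(b)] If $k=j+1$ then $\pi_jT=-\be T$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Putting $U_{r-1}=\tau$ and $U_r=\tau^{-1}$ in $U_jU_kT\in V$ shows that
$T=O(\tau^{3-r})$ as $\tau\to0$. So $L_{r-1}T=0$.

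Suppose $v(r-1)>v(r)$. This means $v(j-1)>k$ if $r=j$, and $v(k-1)>j$ if
$r=k$. In either case the arc through $r-1$ has no endpoint $e<j$ with
$v(e)<k$, so it plays no part in the definition of pivots. Thus the pivots
are unchanged and $(svs)_I=sv_Is$. That arc belongs to every $v_I$, and
$v_I(r)\le v(r)$, so $r-1$ is a descent of every $v_I$. Now apply
Theorem~\ref{MP}(a).

Suppose $v(r-1)<v(r)$. If $r=j$ then $i=j-1$ is the last pivot. If $r=k$ then
$i=v(k-1)$ is the first pivot. In both cases, for $I\not\ni i$, the point
$r-1$ is an ascent of $v_I$ and $v_{I\cup\{i\}}=sv_Is$. Hence
$\pi_{r-1}(\G_{v_I}+\be\G_{v_{I\cup\{i\}}})=-\be\G_{v_I}+\be\G_{v_I}=0$.

(b) Here every pivot has $v(i)<i$. For $I=\{i_1<\dots<i_t\}\ne\emptyset$ we
get $v_I(j)=v(i_t)<i_1=v_I(j+1)$. So $j$ is not a descent of $v_I$, and it is
not a descent of $v$ either.
\end{proof}

Write $v^\circ$ for the matching obtained from $v$ by deleting the arc $j<k$
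and renumbering.

\begin{prop}\label{LT}
Let $v(j)=j+1$. If this arc has a pivot, then $L_jT(v,j)=0$. If it has none,
then
$$
L_jT(v,j)=(-\be^2)^{1-j}\,U_1\cdots U_{j-1}\,\G_{v^\circ},
$$
and $\G_{v^\circ}$ is divisible by $\prod_{m<m'<j}(u_m\oplus u_{m'})$.
\end{prop}

\begin{proof}
Let $j\ge2$ and display only three arguments of
$T=T(U_{j-1};U_j,U_{j+1})$. It is symmetric in the last two by
Proposition~\ref{piT}(b). By~(\ref{sym}), the value of $\pi_j\pi_{j-1}T$ at
$(\tau,\tau^{-1},U)$ is
$$
\frac{\be^2\,T(U;\tau,\tau^{-1})}{(U-\tau)(U-\tau^{-1})}
+O(1)\,T(\tau;U,\tau^{-1})+O(\tau^3)\,T(\tau^{-1};\tau,U)
\qquad(\tau\to0).
$$
The second term is $O(\tau^{3-j})$ because $U_jU_{j+1}T\in V$. The third is
$O(\tau^{5-j})$ because $T\in V$. Taking the coefficient of $\tau^{2-j}$
gives
$$
L_{j-1}(\pi_j\pi_{j-1}T)=-\be^2\,U_{j-1}^{-1}\,L_jT .
$$
By Proposition~\ref{piT}(a), $\pi_j\pi_{j-1}T$ is $0$ if $v(j-1)<j$.
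Otherwise it is $T(v',j-1)$, where $v'$ is obtained by moving the arc to the
position $(j-1,j)$. By induction, $L_jT=0$ unless $v(m)>j+1$ for all $m<j$,
that is, unless there are no pivots. In that case
\begin{equation}\label{Lj}
L_jT=(-\be^2)^{1-j}\,U_1\cdots U_{j-1}\,H_{v^\circ}.
\end{equation}
Here $H_w=L_1\G_{w^+}$, and $w^+$ is $w$ with a new arc $(12)$ placed in
front.

If $i$ is a descent of $w$ then $\pi_iH_w=H_{s_iws_i}$. So to prove
$H_w=\G_w$ we may assume $w=w_M$. Take $v=w_{M+2}$ and $j=M/2+1$. Then
$T=\G_v$ is $\prod_{m<j}(u_m\oplus u_j)(u_m\oplus u_{j+1})$ times $\G_{w_M}$
in the other variables. Each pair of factors contributes $-U_m/\be^2$ to
$L_jT$, and comparison with~(\ref{Lj}) gives $H_{w_M}=\G_{w_M}$.

For the last claim put $r=j-1$, and consider all matchings $w$ that agree
with $\Theta$ beyond a large even $M$ and have $w(m)>r$ for $m\le r$. The
claim holds for $w_M$. If $w$ has an ascent $i<M$ with $i\ne r$, then
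$s_iws_i$ is in the same class and has more inversions, and $\pi_i$ preserves
divisibility by the product. If $w$ has no such ascent, it decreases on
$[1,r]$ and on $[r+1,M]$, which forces $w=w_M$. Downward induction finishes
the proof.
\end{proof}

We can now describe a collision. Fix $h\in\Gamma_n$ and write
$\br qg=J_q(gh)$, using the substitution~(\ref{sub}) in $g$.

\begin{prop}\label{wall}
Suppose $q_i=q_{i+1}=p\ge i-1$ and $g\in V$. If $p\ge i$ then
$\br qg=\br{q-e_i}{\pi_ig}$. If $p=i-1$ then
$$
\br qg=\br{q-e_i}{\pi_ig}+(-\be^2)^pA_0\cdots A_{p-1}\,
J_{q^\circ}\!\left(\frac{h^\circ\,L_ig}{(U_1\cdots U_p)^2}\right),
$$
where $q^\circ$ is $q$ without its entries $i$ and $i+1$.
\end{prop}

\begin{proof}
Write $x=x_i$ and $y=x_{i+1}$. The definition of $\pi_i$ gives
$$
(y\ominus x)\bigl(g-(x\ominus a_p)\pi_ig\bigr)
=(y\ominus a_p)g-(x\ominus a_p)s_ig .
$$
So $\br qg-\br{q-e_i}{\pi_ig}$ is the integral of $\Phi-s_i\Phi$, where
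$$
\Phi=\frac{g\,\Omega}{(x\oplus y)\,[x|a]^{p+1}\,[y|a]^p}.
$$
Here $\Omega$ collects $h$ and all the other factors, and it is symmetric in
$x$ and $y$. The integral of $s_i\Phi$ is the integral of $\Phi$ with the two
contours interchanged. In interchanging them we cross only the pole
$y=\ominus x$, so the difference is the integral of the residue there.

At $y=\ominus x$ the polynomial $h$ becomes $h^\circ$. The factors of
$\Omega$ linking $x$ and $y$ with $x_m$ multiply to $U_m^{-2}$ if $m<i$, and
to $1$ if $m>i+1$. So $\Omega$ no longer depends on $x$. With $\tau=1+\be x$,
the integral over $x$ is
$$
\frac{\be^{2p}}{2\pi\sqrt{-1}}\oint
\frac{g|_{U_i=\tau,\,U_{i+1}=1/\tau}}
{\prod_{c\le p}(\tau/A_c-1)\prod_{c<p}\bigl(1/(\tau A_c)-1\bigr)}\,
\frac{d\tau}\tau ,
$$
and the only possible poles outside the contour are $0$ and $\infty$. The
exponents of the numerator have absolute value at most $i-1\le p$. So there
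is no residue at $\infty$. Near $0$ the integrand is the numerator times
$(-1)^{p+1}A_0\cdots A_{p-1}\tau^{p-1}(1+O(\tau))$. The residue at $0$
vanishes if $p\ge i$, and equals $(-1)^{p+1}A_0\cdots A_{p-1}L_ig$ if
$p=i-1$. The displayed expression is $-\be^{2p}$ times this residue.
\end{proof}

For a state $S=(q,z)$ put $[S;h]=J_q(\G_zh)/(A_{q_1}\cdots A_{q_n})$.

\begin{prop}\label{onestep}
If $S$ is not final, then
$$
[S;h]=\sum_{S\to S'}\wt(S\to S')\,[S';h],
$$
summed over all moves, where $h$ is replaced by $h^\circ$ after a deletion.
\end{prop}

\begin{proof}
Let $T=T(v,j)$, and let $\gamma_0$ be the $\oplus$-sum of the labels of $j$
and $k$ before the move. By Lemma~\ref{corner}(c) and~(\ref{step}),
\begin{equation}\label{expand}
\be\br q{\G_z}=(1+\be\gamma_0)\sum_E\be^{|E|}\br{q-e_E}T-\br q{\G_v}.
\end{equation}
Here $E$ runs over all sets of particles in $\{j,k\}$, and
$e_E=\sum_{r\in E}e_r$.

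Let $r$ and $s$ be as in Proposition~\ref{piT}(a), and let $q'$ be a sequence
with $q'_{r-1}=q'_r\ge r-2$. Propositions~\ref{piT}(a) and~\ref{wall} give
\begin{equation}\label{slide}
\br{q'}{T(v,j)}=\begin{cases}
\br{q'-e_{r-1}}{T(svs,s(j))}&\text{if }v(r-1)>v(r),\\
0&\text{otherwise.}\end{cases}
\end{equation}
We use this to evaluate the terms of~(\ref{expand}).

\medskip
{\sl Case 1: $k\notin E$, or $j$ and $k$ lie in different blocks.}
Let $r\in E$ and let $r_0$ be the first particle of its block.
Apply~(\ref{slide}) $r-r_0$ times. The result is $0$ unless $v(m)>v(r)$ for
$r_0\le m<r$. If these inequalities hold, the entries $q_{r_0},\dots,q_r$
have each been lowered by one, and the end of the arc has moved from $r$ to
$r_0$. If $q_{r_0}=0$, the first entry is now $-1$ and the term vanishes.
Otherwise $r$ has jumped. If $E=\{j,k\}$, treat $k$ first; its jump changes
neither the block of $j$ nor the inequalities $v(m)>k$ for $m<j$.

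So the term for $E$ vanishes unless all members of $E$ are mobile. If they
are, then $\br{q-e_E}T=\sum_I\be^{|I|}\br{q'}{\G_{z'}}$, where $(q',z')$ is
the result of the move~(M1) given by $I$ and $E$.

\medskip
{\sl Case 2: $k\in E$, and $j$ and $k$ lie in the same block.}
These terms add up to $\be X$, where
$$
X=\br{q-e_k}T+\be\br{q-e_j-e_k}T .
$$
In both summands use~(\ref{slide}) to move the right end of the arc from $k$
to $j+1$. If $v(m)<j$ for some $m$ between $j$ and $k$, both summands vanish;
there is then a pivot, so (M2) is not allowed. Otherwise we reach a matching
$v^*$ with the arc $(j,j+1)$, with the same pivots as $v$, and with
$(v^*)^\circ=v^\circ$. Put $T^*=T(v^*,j)$ and $q^*=q-e_{j+1}-\dots-e_k$. By
Proposition~\ref{piT}(b),
$$
X=\br{q^*}{T^*}-\br{q^*-e_j}{\pi_jT^*}.
$$
By Propositions~\ref{wall} and~\ref{LT}, this vanishes unless $q_j=j-1$ and
there are no pivots. These are the conditions for~(M2). When they hold,
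$$
X=J_{q^\circ}\Bigl(\G_{v^\circ}\,h^\circ\prod_{m<j}\frac{A_{m-1}}{U_m}\Bigr),
$$
where $q^\circ$ is $q$ without $q_j$ and $q_k$.

Consider a point of Lemma~\ref{supp} at which $\G_{v^\circ}\ne0$. By the
divisibility in Proposition~\ref{LT}, no index $c$ is used twice among
$t_1,\dots,t_{j-1}$. Since $q_m=m-1$ for $m<j$, this forces $t_m=a_{m-1}$.
So the last product may be omitted, and
$X=J_{q^\circ}(\G_{v^\circ}h^\circ)$.

\medskip
Now divide~(\ref{expand}) by $\be A_{q_1}\cdots A_{q_n}$. The term with
$I=E=\emptyset$ combines with $-\br q{\G_v}$ to give the weight $\gamma_0$.
In the other terms, the change in the normalizing product turns
$1+\be\gamma_0$ into $1+\be\gamma$ for~(M1) and into $1$ for~(M2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $q$ list $\bar\nu$, and let $n=|\bar\nu|$. Apply $h\mapsto h^\circ$
to~(\ref{cab}) until $n$ variables remain, and then apply $J_q$. By
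Proposition~\ref{dual},
$$
c_{\la\mu}^\nu(a,b)=
\frac{J_q\bigl(\GP_\la(x|b)\GP_\mu(x|a)\bigr)}{A_{q_1}\cdots A_{q_n}}.
$$
If $|\bar\la|>n$ then $l(\la)>n$ by parity, and this is $0$. Otherwise it is
$[S(\la,\nu);\GP_\mu]$, by Lemma~\ref{grass}. Apply
Proposition~\ref{onestep} until only final states remain. By
Proposition~\ref{dual} again,
$[S(\emptyset,\rho);\GP_\mu]=\delta_{\rho\mu}$.
\end{proof}

\section{Multiplication rules for Schubert classes and factorial Schur
functions}\label{appl}

Call a particle on site $p$ \emph{improper} if it is joined to a post $c>p$.
A path is \emph{proper} if none of its states has an improper particle.

\begin{lem}\label{improper}
If a state has an improper particle on site $p$, then every path from it to a
final state contains a move of weight $a_{p'}\ominus b_{p'}$ with $p'\le p$.
\end{lem}

\begin{proof}
Final states have no improper particle. So it suffices to show that a move
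either has weight $a_p\ominus b_p$ or leaves an improper particle on a site
$\le p$. Let $e$ be the given particle, joined to post $c>p$, and use the
notation of Lemma~\ref{corner}.

If $e\notin\{j,k\}$, then $e$ keeps its site and its partner can only move to
the right, so $e$ stays improper.

If $e=k$, the posts $0,\dots,c-1$ must all be joined to particles left of
$k$, since otherwise there would be a cell $(k,t)$. There are at most $p<c$
such particles, so this case does not occur.

Let $e=j$, so that $l$ is post $c$. If $l-1>k$, then by Lemma~\ref{corner}(a)
post $c-1$ is joined to a particle left of $j$. That particle is improper,
and the first case applies to it. If $l-1=k$, then after the move post $c-1$
is joined to a particle on a site $\le p$, with equality only if
$I=E=\emptyset$. This particle is improper unless $c-1=p$ and
$I=E=\emptyset$, and then the weight is $a_p\ominus b_p$.
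\end{proof}

Put $\alpha_0=a_1\oplus a_0$ and $\alpha_i=a_i\ominus a_{i-1}$ for $i\ge1$.
These correspond to the simple roots of type $D$. The \emph{positive roots}
$a_p\oplus a_{p'}$ and $a_p\ominus a_{p'}$, $p>p'$, are $\oplus$-sums of
them.

\begin{thm}\label{positive}
For $b=a$ the sum in Theorem~\ref{main} may be restricted to proper paths.
The weight of a proper path is a product of factors $\be$, $\gamma$ and
$1+\be\gamma$, where each $\gamma$ is a positive root. In particular, it is a
nonzero polynomial in $\be,\alpha_0,\alpha_1,\dots$ with nonnegative integer
coefficients.
\end{thm}

\begin{proof}
The first assertion follows from Lemma~\ref{improper}. Consider a move~(M1)
in a proper path. If $k$ is a particle, then $\gamma=a_p\oplus a_{p'}$ with
$p\ne p'$. If $k$ is post $c$, then $\gamma=a_p\ominus a_c$, where $p$ is the
new site of $j$. A mobile particle $j$ has no pivot in its block. So after
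the move, post $c$ is joined to a particle on a site $\le p$, and hence
$c\le p$. Thus $\gamma$ is a positive root, or else $1+\be\gamma=1$. If
$I=E=\emptyset$, then before the move $j$ stood on site $p$ and was joined to
a post beyond $c$, so $c<p$.
\end{proof}

Take $N\ge d$ even and $\be=-1$. Ikeda and Naruse~\cite{IN} construct a ring
homomorphism to the equivariant $K$-theory of the orthogonal Grassmannian
$OG(d,2d)$. It sends $\GP_\la(x|a)$ to the class $\mathcal O^\la$ of the
structure sheaf of a Schubert variety if $\la_1<d$, and to $0$ otherwise. In
the conventions of~\cite{AGM}, it sends the $\be\alpha_i$, $i<d$, to the
elements $e^{-\alpha}-1$ for the simple roots $\alpha$. Putting $a_0=0$ gives
the same statement for $OG(d-1,2d-1)$. In equivariant cohomology, the
Schubert classes of these varieties are represented by
$P_\la(x|a)$~\cite{IMN}. Those of the Lagrangian Grassmannian are represented
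by $2^{l(\la)}P_\la(x|a)$ with $a_0=0$~\cite{I1}.

\begin{cor}
Summing $\wt(\Pi)$ over the proper paths from $S(\la,\nu)$ to
$S(\emptyset,\mu)$, with $b=a$, gives the following.
\begin{enumerate}
\item[(a)] For $\be=-1$, the coefficient of $\mathcal O^\nu$ in
$\mathcal O^\la\mathcal O^\mu$ in the equivariant $K$-theory of a maximal
orthogonal Grassmannian. Each term is $(-1)^{|\nu|-|\la|-|\mu|}$ times a
polynomial in the $e^{-\alpha}-1$ with nonnegative integer coefficients.
\item[(b)] For $\be=0$, the structure constants of its equivariant
cohomology. Each nonzero term is a product of positive roots.
\item[(c)] For $\be=a_0=0$, and after multiplication by
$2^{l(\la)+l(\mu)-l(\nu)}$, the structure constants of the equivariant
cohomology of the Lagrangian Grassmannian. Each nonzero term is a product of
positive roots times a power of $2$, whose exponent may be negative.
\end{enumerate}
\end{cor}

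\begin{proof}
Only the sign in (a) needs comment. With $\deg a_c=1$ and $\deg\be=-1$, the
coefficient $c_{\la\mu}^\nu(a,a)$ is homogeneous of degree
$|\la|+|\mu|-|\nu|$. Each path weight is homogeneous, and by
Theorem~\ref{positive} there is no cancellation. So each has that degree.
\end{proof}

Keep $a$ and $b$ independent and let $\be=0$. By Theorem~\ref{main},
$c_{\la\mu}^\nu(a,b)$ is a sum of products of factors $a_p+a_{p'}$,
$p\ne p'$, and $a_p-b_c$. If $a_0=b_0=0$, then Lemma~\ref{improper} removes
all paths with a factor $a_0-b_c$. The $P_\la$ are the double Schubert
polynomials of the maximal Grassmannian elements in types $B$ and
$D$~\cite{IMN}. So for these elements we have proved Conjecture~1.2
of~\cite{S2}, and its Conjecture~1.1 in type~$B$.

\medskip
We now return to~(\ref{ms}). Let $\be=0$, write $n=N$, and let
$\delta=(n-1,\dots,1,0)$. Lowering the indices of~\cite{MS} by one, we have
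$$
s_\theta(x|b)=\sum_Y\prod_{(i,j)\in\theta}
\bigl(x_{Y(i,j)}-b_{Y(i,j)+j-i-1}\bigr),
$$
summed over the semistandard tableaux $Y$ of shape $\theta$ with entries at
most $n$. For a skew shape, $b$ is doubly infinite. For a partition,
$s_\la(x|a)=\det([x_j|a]^{\la_i+n-i})/\prod_{i<j}(x_i-x_j)$. Hence
$P_{\la+\delta}=\Delta s_\la$, where $\Delta=\prod_{i<j}(x_i+x_j)$.

\begin{prop}\label{typeA}
Let $\mu$ and $\nu$ be partitions with at most $n$ parts.
\begin{enumerate}
\item[(a)] If $\la$ is a partition with at most $n$ parts, then
$m_{\la\mu}^\nu(a,b)$ is the total weight of the paths from
$S(\la+\delta,\nu+\delta)$ to $S(\delta,\mu+\delta)$.
\item[(b)] Let $\theta=\la/\kappa$ be any skew shape, $r=l(\la)$ and
$K=\kappa_1+r$. Put
\begin{gather*}
\tilde b_i=b_{i-r},\qquad
\tilde a=(\tilde b_0,\dots,\tilde b_{K-1},a_0,a_1,\dots),\\
\tilde\mu=(\kappa_1+\mu_1,\dots,\kappa_1+\mu_n),\qquad
\tilde\nu=(\kappa_1+\nu_1,\dots,\kappa_1+\nu_n,\kappa_1,\dots,\kappa_r).
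\end{gather*}
Then $m_{\theta\mu}^\nu(a,b)=m_{\la\tilde\mu}^{\tilde\nu}(\tilde a,\tilde b)$,
where the right side is taken in $n+r$ variables.
\end{enumerate}
\end{prop}

\begin{proof}
(a) At the start all particles are joined to posts. This persists as long as
the corner $(j,k)$ has $k>n$. When no cell has $t>n$, such a matching is
$z_\delta$. Any further move lowers the number of arcs between particles and
posts, and no move raises it. So if $W_\rho$ is the total weight of the paths
to $S(\delta,\rho+\delta)$, Proposition~\ref{onestep} gives
$$
[S(\la+\delta,\nu+\delta);h]=\sum_\rho W_\rho\,[S(\delta,\rho+\delta);h]
\qquad(h\in\Gamma_n).
$$
The polynomials of all these states are divisible by $\Delta$. By
Lemma~\ref{supp}, both sides depend only on the values of $h$ at finitely
many points $(a_{c_1},\dots,a_{c_n})$ with distinct $c_i$. Up to order, these
points are separated by $x_1+\dots+x_n\in\Gamma_n$. So the identity holds for
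every symmetric $h$. Take $h=s_\mu(x|a)$ and use Proposition~\ref{dual}.

(b) Let $y=(y_1,\dots,y_r)$. The tableau formula gives
$$
s_\la(y,x|\tilde b)=\sum_\rho s_\rho(y|\tilde b)\,s_{\la/\rho}(x|b).
$$
Let $y$ run over the tuples of distinct elements of
$\{\tilde b_0,\dots,\tilde b_{K-1}\}$. As functions of such $y$, the
$s_\rho(y|\tilde b)$ with $\rho_1>\kappa_1$ vanish, and the others are
linearly independent, by the Vanishing Theorem of~\cite[\S2]{MS}. If
$\sigma_n\ge\kappa_1$, the determinant defining $s_\sigma(x,y|\tilde a)$ is
block triangular, so
$$
s_\sigma(x,y|\tilde a)=D\cdot s_{(\sigma_1-\kappa_1,\dots,\sigma_n-\kappa_1)}(x|a)\,
s_{(\sigma_{n+1},\dots,\sigma_{n+r})}(y|\tilde b),\qquad
D=\frac{\prod_i[x_i|\tilde b]^K}{\prod_{i,j}(x_i-y_j)}.
$$
By (a), only partitions $\sigma\supseteq\tilde\mu$ occur in the expansion of
$s_\la(x,y|\tilde b)s_{\tilde\mu}(x,y|\tilde a)$. Divide that expansion by
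$D$ and compare the coefficients of $s_\kappa(y|\tilde b)s_\nu(x|a)$.
\end{proof}

\noindent{\bf Remark.}
The equivariant $K$-theory of the Lagrangian Grassmannian is described by the
functions $GQ_\la$ of~\cite{IN}. They are defined by~(\ref{GP}) with the
factor $x_i\ominus a_0$ replaced by $x_i\oplus x_i$. Since
$x\oplus x=-\be x\,(x\ominus(-2/\be))$, we have
$$
GQ_\la(x|a_1,a_2,\dots)=(-\be)^r\,
\GP_{(\la_1+1,\dots,\la_r+1)}(x|0,-2/\be,a_1,a_2,\dots),\qquad r=l(\la).
$$
So Theorem~\ref{main} also computes the products of these functions. The
substitution introduces signs, however, and we have not found a positive rule
in this case.

\end{document}
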